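\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Conjecture}[Theorem]{Conjecture}
\newtheorem{Question}[Theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\LL}{\mathcal L}
\newcommand{\MM}{\mathcal M}
\newcommand{\kd}{\kappa_{\mathrm d}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Unstable modes of steady 3D flows]{Steady 3D Navier--Stokes flows
with more unstable modes than the Landau--Lifshitz number}
\author{Claude}
\date{Autonomous unpublished manuscript}

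\begin{abstract}
We construct smooth steady solutions of the 3D periodic Navier--Stokes
equations with at least $cG^{3/2}(\log G)^{3/4}$ unstable eigenvalues, where
$G$ is the Grashof number of the force in $H^{-1}$. The Landau--Lifshitz
number of every solution with the same force is at most $G^{3/2}$. Hence, even
for time-independent forces, no constant multiple of this number bounds the
number of positive Lyapunov exponents or the dimension of the global attractor.

\bigskip

KEY WORDS: Navier--Stokes equations, degrees of freedom, Kolmogorov's
wavenumber, global attractor, instability.

CLASSIFICATION CODE: 35Q30, 37L30, 76E05.
\end{abstract}

\maketitle

\section{Introduction}

A viscous incompressible fluid in the periodic box $\T^3=[0,L]^3$ obeys the
Navier--Stokes equations (NSE)
\begin{equation}\label{nse}
\left\{
\begin{array}{l}
u_t+(u\cdot\nabla)u-\nu\Delta u+\nabla p=f,\\
\dv u=0.
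\end{array}
\right.
\end{equation}
The velocity $u$ and the force $f$ have zero mean. Throughout the paper $f$
does not depend on time.

Our subject is the relation between the number of degrees of freedom of a flow
and Kolmogorov's wavenumber
\begin{equation}\label{kd}
\kd=\Big(\frac{\varepsilon}{\nu^3}\Big)^{1/4},\qquad
\varepsilon=\frac{\nu}{L^3}\big\langle\|\nabla u\|_2^2\big\rangle,
\end{equation}
where $\langle\cdot\rangle$ is the long time average. Landau and Lifshitz
\cite{LL} counted one degree of freedom for each cell of size $\kd^{-1}$, which
gives $(L\kd)^3$ in total. We show that this count is not an upper bound, even
for a smooth steady flow.

The rigorous study of this count began with Ruelle \cite{R} and Lieb
\cite{Lieb}. They estimated the number $N$ of nonnegative Lyapunov exponents
of a regular flow by
\begin{equation}\label{lieb}
N\lesssim L^3\Big(\frac{\varepsilon_*}{\nu^3}\Big)^{3/4},\qquad
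\varepsilon_*=\nu\Big\langle\frac1{L^3}\int_{\T^3}|\nabla u|^{5/2}\,dx
\Big\rangle^{4/5}.
\end{equation}
Constantin, Foias, Manley, and Temam \cite{CFMT,CFT} proved bounds of the same
form for the dimension of invariant sets of regular solutions, with the
dissipation rate defined through the maximum or the $L^{5/2}$ norm of
$\nabla u$. These rates are larger than $\varepsilon$ and are not controlled by
the energy inequality. See \cite{Tran} for a discussion of this gap and
\cite{FMRT} for background. In a related direction, Cheskidov and Dai
\cite{CD} bounded the time average of a determining wavenumber by $\kd$, up to
a logarithm, for flows that are not intermittent. Lower bounds for the
dimension were obtained from the instability of shear flows \cite{GT,Liu}, and
none that we know of exceeds the Landau--Lifshitz count. The statement that
these works leave undecided is the following.

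\begin{Conjecture}[Landau--Lifshitz bound]\label{conj}
There is an absolute constant $C$ such that, for every time-independent force,
each regular flow has at most $C(1+(L\kd)^3)$ positive Lyapunov exponents. The
dimension of the global attractor obeys the same bound, with $\kd$ maximized
over all solutions.
\end{Conjecture}

We disprove both assertions. Let $G=\nu^{-2}L^{1/2}\|f\|_{H^{-1}}$ be the
Grashof number. Every Leray--Hopf solution satisfies $(L\kd)^3\le G^{3/2}$
(see Section~\ref{sec:long}). For a steady solution $u$, let $N(u)$ be the
number of eigenvalues of the linearized operator with positive real part,
counted with algebraic multiplicity.

\begin{Theorem}\label{thm}
There is an absolute constant $c>0$ with the following property. For any
$\nu,L>0$ there are smooth time-independent forces of zero mean, with
arbitrarily large $G$, for which \eqref{nse} has a smooth steady solution $u$
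of zero mean with
\[
N(u)\ge c\,G^{3/2}(\log G)^{3/4}.
\]
In particular, the weak global attractor $\mathcal A$ satisfies
\[
\dim_{\mathrm H}\mathcal A\ge N(u)\ge c\,(\log G)^{3/4}\sup(L\kd)^3,
\]
where the supremum is over all Leray--Hopf solutions with this force.
\end{Theorem}

The bound on the dimension comes from the unstable manifold of $u$, which
consists of smooth solutions. It has nothing to do with blow-up or
non-uniqueness.

To explain the mechanism, take $\nu=1$, $L=D\gg1$, and a stream of unit speed.
During one trip around the box, a disturbance with streamwise wavenumber $k$
loses a factor $e^{-k^2D}$ to viscosity and a power of $D$ to spreading. If it
then meets an amplifier whose gain is a larger power of $D$, all wavenumbers
$k\lesssim(D^{-1}\log D)^{1/2}$ become unstable. We build such an amplifier
with dissipation \emph{independent of $D$}, out of $64$ small vortical
structures that are nearly neutrally stable. About $D\log D$ amplifiers serve
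the whole stream. They dissipate so little that
$\kd\sim D^{-1/2}(\log D)^{1/4}$, which is below the unstable wavenumbers.

There are two difficulties. First, we need a localized flow in a stream with a
simple and nondegenerate neutral mode. We find one for a flexible linear model
and transfer it to the NSE by splitting at a large wavenumber. Second, the
pressure carries each amplified signal back upstream. This feedback decays like
$|x|^{-3}$, while a wake decays like $|x|^{-3/2}$, and a Cantor-like
arrangement of the structures turns this difference into the required gain.

Several ingredients are known. The linear model describes the anisotropic
kinetic alpha effect of Frisch, She, and Sulem \cite{FSS}. The removal of
multiplicities is in the spirit of Uhlenbeck \cite{U}. Feedback loops built
from an amplifier are a familiar source of instability in fluids \cite{HM}.
Arrays of localized unstable vortices were used for lower bounds in two
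dimensions in \cite{KISZ}. There each vortex contributes a bounded number of
modes, whereas each of our amplifiers contributes about $(D\log D)^{1/2}$.

Our forces have a small-scale component, so the theorem says nothing against
the Landau--Lifshitz count for turbulence driven only at large scales. Also,
the excess is logarithmic, while \eqref{lieb} would allow $N(u)$ to be about
$G^{9/5}$ for our flows. We do not know the answer to the following.

\begin{Question}
Can a steady solution have more than $G^{3/2+\delta}$ unstable eigenvalues, for
a fixed $\delta>0$ and arbitrarily large $G$?
\end{Question}

\section{Preliminaries}

\subsection{Notation}
\begin{itemize}
\item $A\lesssim B$ means $A\le CB$ with $C$ independent of the large
parameters $\Lambda$ and $D$ introduced below, and $A\sim B$ means
$A\lesssim B\lesssim A$.
\item $x=(x_1,x')\in\R\times\R^2$, and $y\in\R^2$ is identified with $(0,y)$.
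\item $B$ is the open unit ball of $\R^3$, and $\mathbb S$ is the space of real
symmetric $3\times3$ matrices.
\item $\PP$ is the Leray projector, with symbol
$P(\xi)=I-\xi\otimes\xi/|\xi|^2$.
\item $(\cdot,\cdot)$ is the bilinear $L^2$ pairing, and $*$ denotes the
corresponding transpose.
\item $A_wv=w\otimes v+v\otimes w$. For divergence-free fields,
$\dv A_wv=w\cdot\nabla v+v\cdot\nabla w$.
\end{itemize}

\subsection{The Oseen kernel}
Let $\Gamma(x,t)$ be the kernel of $-e^{t\Delta}\PP\dv$ on $\R^3$. Thus
$\hat\Gamma(\xi,t)F=-ie^{-t|\xi|^2}P(\xi)F\xi$ for $F\in\mathbb S$, and
\begin{equation}\label{gamma}
\Gamma(x,t)=t^{-2}\Gamma(x/\sqrt t,1),\qquad
|\partial_t^j\nabla^n\Gamma(x,t)|\lesssim(|x|+\sqrt t)^{-4-2j-n}.
\end{equation}
For $\re\lambda\ge0$, the divergence-free solution of
$\lambda v+\partial_1v-\Delta v+\nabla p=-\dv F$ is the convolution
$v=\OO_\lambda F$ of $F$ with the kernel
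\begin{equation}\label{oseen}
O_\lambda(x)=\int_0^\infty e^{-\lambda t}\,\Gamma(x-te_1,t)\,dt .
\end{equation}
Inserting \eqref{gamma} gives, uniformly in $\lambda$ and for $|x|\ge1$,
\begin{equation}\label{decay}
|O_\lambda(x)|\lesssim|x|^{-3/2},\qquad
|O_\lambda(x)|\lesssim|x'|^{-3},\qquad
|O_\lambda(x)|\lesssim|x|^{-3}\ \text{ if }x_1\le0.
\end{equation}
Write $\OO=\OO_0$. Since
$\int_{2B}|\Gamma(x-te_1,t)|\,dx\lesssim\min\{t^{-1/2},t^{-4}\}$, we also have
\begin{equation}\label{lip}
\|\OO_\lambda-\OO\|_{L^2(B)\to L^2(B)}\lesssim|\lambda|.
\end{equation}
The symbol of $\OO$ is $F\mapsto-iP(\xi)F\xi/(i\xi_1+|\xi|^2)$, so $\OO$ is
bounded from $L^2(\R^3)$ to $H^1(B)$. For compactly supported $h$, the field
$\OO^*h$ is the symmetric gradient of the decaying divergence-free solution of
$-\partial_1\varphi-\Delta\varphi+\nabla p=h$.

\subsection{Compact operators}\label{sec:compact}
We use two standard tools. The first is the Lyapunov--Schmidt reduction. Let
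$K$ be compact, and let $\phi_1,\dots,\phi_r$ and $\psi_1,\dots,\psi_r$ be bases
of $\ker(1-K)$ and $\ker(1-K^*)$. For $\tilde K$ near $K$ there are an
$r\times r$ matrix $M(\tilde K)$ and vectors $\phi_j(\tilde K)$, analytic in
$\tilde K$, such that $M(K)=0$, $\phi_j(K)=\phi_j$,
\[
dM_{ij}(K')=(K'\phi_j,\psi_i),\qquad
\ker(1-\tilde K)=\Big\{\sum c_j\phi_j(\tilde K):M(\tilde K)c=0\Big\}.
\]
The kernel of $1-\tilde K^*$ is described in the same way by the transposed
matrix.

The second is the theory of Gohberg and Sigal \cite{GS}. Let $K(\lambda)$ be a
holomorphic family of compact operators near a closed rectangle $Q$, with
$1-K$ invertible on $\partial Q$. The \emph{index} of $1-K$ is the number of
points of $Q$ where it is not invertible, counted with multiplicity. For
matrices it is the number of zeros of the determinant. The index is additive
under products and is the same for $1-XY$ and $1-YX$. It does not change when
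$K$ is replaced by $\tilde K$ with $\|(1-K)^{-1}(\tilde K-K)\|<1$ on
$\partial Q$. If $1-K=(\lambda-\LL)(\lambda-\LL_0)^{-1}$ and $\LL_0$ has no
spectrum in $Q$, the index is the total algebraic multiplicity of the
eigenvalues of $\LL$ in $Q$.

\subsection{Unique continuation}

\begin{Lemma}\label{le:uc}
Let $v$ be a smooth, compactly supported, divergence-free solution of
$-\Delta v+\nabla p=\mathcal Dv$ in $\R^3$, where $\mathcal D$ is a first order
operator with smooth coefficients. Then $v=0$.
\end{Lemma}

\begin{proof}
We may normalize $p$ to have compact support. Let $\gamma=se^{\mu x_1}$. The
Carleman estimate with two large parameters (see \cite{FI}) states that, for
$g$ supported in a fixed ball, $\mu\ge\mu_0$, $s\ge s_0(\mu)$, and $j=0$,
\[
\int\gamma^j\big(\mu^4\gamma^3|g|^2+\mu^2\gamma|\nabla g|^2
+\gamma^{-1}|\nabla^2g|^2\big)e^{2\gamma}\le C\int\gamma^j|\Delta g|^2e^{2\gamma},
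\]
with $C$ independent of $\mu$ and $s$. Applying it to $\gamma^{1/2}g$ gives the
case $j=1$. Use $j=0$ for $p$, which solves $\Delta p=\dv\mathcal Dv$, and
$j=1$ for $v$. After absorbing lower order terms we get
\[
\mu^2\int\gamma|\nabla p|^2e^{2\gamma}
\le C\int\big(|v|^2+|\nabla v|^2+|\nabla^2v|^2\big)e^{2\gamma}
\le C\int\gamma|\nabla p|^2e^{2\gamma}.
\]
For large $\mu$ all these integrals must vanish.
\end{proof}

\section{Long time behavior: Grashof and Kolmogorov's numbers}\label{sec:long}

We use the norm $\|f\|_{H^{-1}}=\|(-\Delta)^{-1/2}f\|_2$ and the average
$\langle g\rangle=\limsup_{T\to\infty}\frac1T\int_0^Tg\,dt$. The energy
inequality gives
$\langle\|\nabla u\|_2^2\rangle\le\nu^{-2}\|f\|_{H^{-1}}^2$ for every
Leray--Hopf solution. By \eqref{kd}, this is the same as
\begin{equation}\label{kG}
(L\kd)^3\le G^{3/2}.
\end{equation}

The weak global attractor $\mathcal A$ is the set of values of Leray--Hopf
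solutions that are defined for all real times and bounded in $L^2$
\cite{FMRT}. Let $u$ be a smooth steady solution. Its Lyapunov exponents are
the real parts of the eigenvalues of
\[
\LL v=\PP(\nu\Delta v-\dv A_uv).
\]
The eigenvalues with positive real part give a local unstable manifold of
dimension $N(u)$ \cite{BV,H}. It is a graph over a neighborhood of zero in the
unstable subspace. Through each of its points passes a smooth solution that
tends to $u$ as $t\to-\infty$, and Leray's theorem continues this solution
forward. Hence the manifold lies in $\mathcal A$. The unstable projection is
bounded in $L^2$, so in the $L^2$ metric
\begin{equation}\label{dim}
\dim_{\mathrm H}\mathcal A\ge N(u).
\end{equation}

The quantities $G$, $L\kd$, and $N(u)$ are invariant under the scaling of
\eqref{nse}. From now on $\nu=1$ and $L=D$ is large.

\section{Construction of a resonator}\label{sec:res}

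A \emph{scatterer} is a smooth function $\alpha$, compactly supported in $B$,
with values in the linear maps $\R^3\to\mathbb S$. An example is $\alpha=A_w$
with $w\in C_c^\infty(B)$. Let $K_\alpha v=\OO(\alpha v)|_B$, a compact operator
on $L^2(B)$ and on $H^1(B)$. An element $\phi\in\ker(1-K_\alpha)$ extends to
$\R^3$ as the smooth field $\OO(\alpha\phi)$, which tends to zero at infinity.
When $\alpha=A_w$, it is a neutral mode of the flow $e_1+w$.

We call $\alpha$ a \emph{resonator} if $\ker(1-K_\alpha)$ and
$\ker(1-K_\alpha^*)$ are one-dimensional, spanned by real fields $\phi$ and
$\psi$, and
\begin{equation}\label{nondeg}
m(e_1)\ne0,\qquad m(e_2)\neq0,
\end{equation}
where
\[
m(\xi)=\beta\cdot P(\xi)\Sigma\,\xi,\qquad
\Sigma=\int_B\alpha\phi\,dx,\qquad\beta=\int_B\psi\,dx.
\]
The matrix $\Sigma$ describes the wake emitted by the neutral mode, and the
vector $\beta$ describes its sensitivity to an incoming flow.

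\begin{Proposition}\label{prop}
There is a divergence-free $w\in C_c^\infty(B)$ such that $A_w$ is a resonator.
\end{Proposition}

\subsection{General scatterers}
To $\psi\in\ker(1-K_\alpha^*)$ we attach the field $E=\OO^*\psi$. Then
$\psi=\alpha^*E$, and $(K_{\alpha'}v,\psi)=(\alpha'v,E)$ for every scatterer
$\alpha'$. Let $B'\subset B$ be a closed concentric ball containing the support
of $\alpha$. Outside $B'$ the fields $\phi$ and $E$ are analytic. We claim that,
also for complex $\phi$ and $\psi$,
\begin{equation}\label{uc}
\text{if }\phi\ne0\text{ and }\psi\ne0,\text{ then neither }\phi\text{ nor }E
\text{ vanishes on an open set outside }B'.
\end{equation}
For $\phi$ this follows from analyticity and Lemma~\ref{le:uc}. If $E$ vanishes
on such a set, it is the symmetric gradient of a field $\varphi$ that is a rigid
motion outside $B'$. Since $\varphi$ decays, it vanishes there.
Lemma~\ref{le:uc} then gives $\varphi=0$, and so $\psi=0$.

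\begin{Lemma}\label{le:model}
There exists a resonator.
\end{Lemma}

\begin{proof}
Let $\mathcal U=\{\Sigma\in\mathbb S:\Sigma_{13}\ne0,\ \Sigma_{23}\ne0\}$.

\emph{Step 1: a neutral mode with $\Sigma\in\mathcal U$.} For each
$x\in\overline B$, the map $\sigma\mapsto(\OO\sigma)(x)$ from
$C_c^\infty(B;\mathbb S)$ to $\R^3$ is onto. Otherwise a nonzero fundamental
solution of the transposed Oseen system, with pole at $x$, would have zero
symmetric gradient in $B\setminus\{x\}$. By analyticity and decay it would then
vanish identically. By compactness, one finite-dimensional space of fields
$\sigma$ gives surjectivity for all $x$ in a neighborhood of $\overline B$.
Sard's theorem now provides $\sigma$ such that $\int\sigma\in\mathcal U$ and all
zeros of $\phi=\OO\sigma$ in $\overline B$ are nondegenerate.

For $g\in C_c^\infty(B)$ and $i\ne j$, consider the symmetric tensor whose only
nonzero entries are $\tau_{ii}=\partial_j^2g$, $\tau_{jj}=\partial_i^2g$, and
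$\tau_{ij}=\tau_{ji}=-\partial_i\partial_jg$. It has zero divergence and zero
integral. Adding such tensors to $\sigma$ changes neither $\phi$ nor
$\int\sigma$, and lets us arrange that $\sigma=0$ at every zero of $\phi$.

Near a zero, the components of $\phi$ are coordinates, so $\sigma=\alpha\phi$
with a smooth $\alpha$. Elsewhere take $\alpha a=(a\cdot\phi)\sigma/|\phi|^2$.
A partition of unity gives a scatterer with $\alpha\phi=\sigma$, that is,
$\phi=K_\alpha\phi$.

\emph{Step 2: a one-dimensional kernel.} Among the scatterers that have a
neutral mode $\phi_1$ with $\int\alpha\phi_1\in\mathcal U$, choose one with the
smallest $r=\dim\ker(1-K_\alpha)$. Suppose that $r\ge2$. Complete $\phi_1$ to a
basis and apply the Lyapunov--Schmidt reduction, so that
$dM_{ij}(\alpha')=(\alpha'\phi_j,E_i)$.

By \eqref{uc}, the functionals $dM_{11},\dots,dM_{r1}$ are linearly
independent. Hence every $\alpha'$ annihilated by them is tangent to a curve of
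scatterers on which the first column of $M$ vanishes. These scatterers have a
neutral mode near $\phi_1$, so the minimality of $r$ forces $M=0$ along the
curve. Therefore each $dM_{i2}$ is a linear combination of
$dM_{11},\dots,dM_{r1}$. Since $\alpha'$ is arbitrary, this means that
\[
\phi_2\otimes E_i=\sum_jc_{ij}\,\phi_1\otimes E_j\quad\text{in }B
\]
for a constant matrix $(c_{ij})$. A left eigenvector of this matrix, with
eigenvalue $\mu$, gives a nontrivial combination $E$ of the $E_i$ with
$(\phi_2-\mu\phi_1)\otimes E=0$ in $B$. This contradicts \eqref{uc}. So $r=1$,
and we write $\phi=\phi_1$.

\emph{Step 3: condition \eqref{nondeg}.} The vectors $P(e_1)\Sigma e_1$ and
$P(e_2)\Sigma e_2$ are nonzero because $\Sigma\in\mathcal U$. Let $c$ be one of
them, and suppose that $\beta\cdot c=(c,\psi)=0$. Then $v=c+K_\alpha v$ has a
solution. It extends to $\R^3$, is divergence-free, is analytic outside $B'$,
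and tends to $c$ at infinity.

We claim that $\phi\times v\not\equiv0$ outside $B'$. Otherwise $\phi=hv$ in a
half-space $\{x\cdot c>R\}$, where $v\cdot\nabla h=0$ and $h\to0$ at infinity.
For large $R$ the streamlines of $v$ stay in this half-space and go to
infinity. Thus $h=0$, contrary to \eqref{uc}.

Take a cutoff $\chi\ge0$ that is positive at a point of $B\setminus B'$ where
$\phi\times v\ne0$ and $E\ne0$. Set
\[
\alpha'a=\chi\,\big((\phi\times a)\cdot(\phi\times v)\big)E,\qquad a\in\R^3.
\]
Then $\alpha'\phi=0$ and $(\alpha'v,E)>0$. For small $t$, the kernel of
$1-K_{\alpha+t\alpha'}$ is still spanned by $\phi$, and $\Sigma$ is unchanged.
The kernel of the transpose is spanned by $\psi_t=\psi+O(t)$, and
\[
(c,\psi_t)=((1-K_\alpha)v,\psi_t)=t(K_{\alpha'}v,\psi_t)=t(\alpha'v,E)+O(t^2).
\]
This is nonzero for small $t\ne0$. The condition $\beta\cdot c\ne0$ is open, so
we can treat the two vectors $c$ one after the other.
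\end{proof}

\subsection{Splitting at a large wavenumber}
We now imitate a general scatterer by an oscillating flow. Let
$W(y)=\sum_\zeta a_\zeta e^{i\zeta\cdot y}$ be a real divergence-free
trigonometric polynomial, with frequencies $\zeta\in\R^3\setminus\{0\}$. Let
$S=\Delta^{-1}\PP\dv$. Its symbol is
$S(\zeta)F=-iP(\zeta)F\zeta/|\zeta|^2$, and we set $S(0)=0$. For $v\in\R^3$
define
\[
\mathcal C(W)v=\text{the mean value of }A_WSA_WSA_Wv.
\]

\begin{Lemma}\label{le:span}
The maps $\mathcal C(W)$ and the maps $v\mapsto(b\cdot v)I$, $b\in\R^3$, span the
space of all linear maps $\R^3\to\mathbb S$.
\end{Lemma}

\begin{proof}
Take $W=\cos y_2\,e_1+t\,g\,e_3$ with $g=\cos y_1(1+\cos y_2)$. The
coefficient of $t^2$ in $\mathcal C(W)$ lies in the span. All fields here are
independent of $y_3$, so $t$ enters $SA_Wv$ and $SA_WSA_Wv$ only through their
third components, and linearly. Hence this coefficient has the form
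$v\mapsto(b\cdot v)\,e_3\otimes e_3$, and $b_3=0$ because $SA_We_3=0$.

Let $h=\Delta^{-1}g=-\cos y_1(1+\frac12\cos y_2)$. Then
\[
SA_We_1=t\,\partial_1h\,e_3,\qquad
SA_WSA_We_1=-t\,\Delta^{-1}(h\cos y_2)\,e_3.
\]
So $b_1$ is the mean of $-2h^2\cos y_2$, which equals $-\frac12$. Rotating $W$,
we find that the span contains $v\mapsto(b\cdot v)\,a\otimes a$ whenever
$b\perp a$.

Let a tensor $T_{ijk}=T_{jik}$ annihilate the span. Then the quadratic map
$T(a,a,\cdot)$ is parallel to $a$, so it equals $(b\cdot a)a$ for a fixed vector
$b$. Since also $\sum_iT(e_i,e_i,\cdot)=0$, we get $b=0$ and $T=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop}]
Let $\alpha$ be a resonator. By \eqref{uc} there is a scatterer $\alpha'$ with
$(\alpha'\phi,E)\neq0$. Put $\alpha_s=\alpha+s\alpha'$ for $|s|\le1$. A term
$v\mapsto(b(x)\cdot v)I$ only changes the pressure, and affects neither
$K_\alpha$ nor $m$. By Lemma~\ref{le:span} we may thus assume that $\alpha_s$ is
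a finite sum of terms $c(x)\mathcal C(W)$ with $c\in C_c^\infty(B)$.

If $\chi\in C_c^\infty(B)$ equals one on the support of $c$, then
$6c=(c+\chi)^3+(c-\chi)^3-2c^3$. So we may write
$\alpha_s=\sum_jb_j^3\,\mathcal C(W_j)$, with $b_j\in C_c^\infty(B)$ affine in
$s$. Replace $W_j(y)$ by $R^{2j/3}W_j(R^jy)$, which leaves $\mathcal C(W_j)$
unchanged. For large $R$, three frequencies can sum to zero only if they belong
to the same $W_j$. Hence
\[
\alpha_s(x)=\mathcal C(W(x,\cdot)),\qquad
W(x,y)=\sum_jb_j(x)W_j(y)=\sum_\zeta a_\zeta(x)e^{i\zeta\cdot y}.
\]
For a large wavenumber $\Lambda$ define
\[
w=\Lambda^{-1/3}\curl\sum_\zeta\frac{i\zeta\times a_\zeta}{|\zeta|^2}
e^{i\Lambda\zeta\cdot x}
=\Lambda^{2/3}\sum_\zeta\big(a_\zeta+O(\Lambda^{-1})\big)e^{i\Lambda\zeta\cdot x},
\]
where the error is measured in $C^1$.

Let $\Pi$ be the Fourier multiplier $\chi_0(\xi/\Lambda)$. Here
$\chi_0\in C_c^\infty$ is real and even, equals one near the origin, and
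vanishes at all nonzero sums of at most three frequencies $\zeta$. Put
$\OO^\sharp=\OO(1-\Pi)$. The symbol of $\OO^\sharp$ is $O(\Lambda^{-1})$ and has
gradient $O(\Lambda^{-2})$. Let $\zeta$ be a sum of at most three frequencies,
and let $g\in H^1(\R^3)$. By Plancherel's theorem,
\begin{equation}\label{split}
\begin{split}
\|\Pi(e^{i\Lambda\zeta\cdot x}g)-\delta_{\zeta,0}\,g\|_2
&\lesssim\Lambda^{-1}\|g\|_{H^1},\\
\|\OO^\sharp(e^{i\Lambda\zeta\cdot x}g)
-\Lambda^{-1}e^{i\Lambda\zeta\cdot x}S(\zeta)g\|_2
&\lesssim\Lambda^{-2}\|g\|_{H^1}.
\end{split}
\end{equation}
Write $A=A_w$. Since $\|\OO^\sharp A\|_{L^2\to L^2}\lesssim\Lambda^{-1/3}$, the
high modes can be eliminated:
\begin{equation}\label{factor}
1-K_A=(1-\OO\Pi\mathcal S)(1-\OO^\sharp A),\qquad
\mathcal S=\sum_{n\ge0}A(\OO^\sharp A)^n.
\end{equation}
The last factor is invertible on $L^2(B)$, and hence on $H^1(B)$. We claim that,
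uniformly in $s$,
\begin{equation}\label{homog}
\|\Pi\mathcal Sv-\alpha_sv\|_{L^2(\R^3)}\lesssim\Lambda^{-1/3}\|v\|_{H^1(B)}.
\end{equation}
Let $\|v\|_{H^1(B)}=1$. We apply \eqref{split} to the first terms of
$\Pi\mathcal Sv$.
\begin{itemize}
\item The term $n=0$ is $O(\Lambda^{-1/3})$, because $w$ has no zero frequency.
\item The term $n=1$ equals, up to $O(\Lambda^{-2/3})$,
\[
\Lambda^{1/3}\sum_\zeta A_{a_{-\zeta}}S(\zeta)A_{a_\zeta}v
=-i\Lambda^{1/3}\sum_\zeta\frac{v\cdot\zeta}{|\zeta|^2}
(a_{-\zeta}\otimes a_\zeta+a_\zeta\otimes a_{-\zeta}).
\]
This sum vanishes, since the summand is odd in $\zeta$.
\item The term $n=2$ equals $\mathcal C(W(x,\cdot))v+O(\Lambda^{-1})$.
\item The terms $n\ge3$ add up to
$O(\Lambda^{2/3}\Lambda^{-1})=O(\Lambda^{-1/3})$.
\end{itemize}
This proves \eqref{homog}. Thus $\OO\Pi\mathcal S\to K_{\alpha_s}$ in the
operator norm of $H^1(B)$ as $\Lambda\to\infty$, uniformly in $s$.

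The scalar function $M(K_{\alpha_s})$ changes sign at $s=0$. By the
intermediate value theorem there is $s=s(\Lambda)\to0$ for which
$M(\OO\Pi\mathcal S)=0$. For this $s$, the operator $1-\OO\Pi\mathcal S$ and its
transpose have one-dimensional kernels. They are spanned by
$\tilde\phi\to\phi$ in $H^1(B)$ and by $\tilde\psi\to\psi$ in the dual space.

By \eqref{factor}, the kernel of $1-K_A$ is spanned by
$\phi_w=(1-\OO^\sharp A)^{-1}\tilde\phi$, and that of $1-K_A^*$ by $\tilde\psi$.
In particular, the vector $\beta$ of $A$ converges to that of $\alpha$. Finally,
$A\phi_w=\mathcal S\tilde\phi$. If $\chi\in C_c^\infty(\R^3)$ equals one on $B$,
then
\[
\int A\phi_w=\int\chi\,\Pi\mathcal S\tilde\phi+O(\Lambda^{-1/3})
\longrightarrow\int\alpha\phi .
\]
So \eqref{nondeg} holds for $A$ when $\Lambda$ is large.
\end{proof}

\subsection{The response of a resonator}
Fix $w$ as in Proposition~\ref{prop}. From now on $\phi,\psi,\Sigma,\beta,m$
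refer to $A_w$. The resolvent of $K_{A_w}$ has a pole at $1$, of some order
$q\ge1$. Its leading coefficient takes values in $\ker(1-K_{A_w})$ and vanishes
on the range of $1-K_{A_w}$. After normalizing $\psi$, it is therefore the map
$v\mapsto(v,\psi)\phi$.

For small $\epsilon>0$ let $w_\epsilon=w/(1+\epsilon)$, and consider on $L^2(B)$
\[
T(\lambda)=A_{w_\epsilon}(1-\OO_\lambda A_{w_\epsilon})^{-1}
=A_w(1+\epsilon-\OO_\lambda A_w)^{-1}.
\]
By \eqref{lip}, the inverse exists if $\re\lambda\ge0$ and
$\epsilon^{-q}|\lambda|$ is small, and
\begin{equation}\label{T}
\|\epsilon^qT(\lambda)v-(v,\psi)A_w\phi\|_2
\lesssim(\epsilon+\epsilon^{-q}|\lambda|)\|v\|_2.
\end{equation}
So the gain $\epsilon^{-q}$ can be made as large as we like, while
$w_\epsilon$ stays bounded.

The Fourier transform of
$y\mapsto\beta\cdot\int_\R\Gamma(se_1+y,1)\Sigma\,ds$, $y\in\R^2$, equals
$-ie^{-1}m(e_2)\ne0$ at the frequency $e_2$. Hence we can fix $\eta\in\R^2$ such
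that
\begin{equation}\label{J0}
\beta\cdot J_0\Sigma\ne0,\qquad J_0=\int_\R\Gamma(se_1+\eta,1)\,ds.
\end{equation}

\section{Definition of the steady flow}\label{sec:flow}

We start with one amplifier. Let
\[
g_n=\tfrac{31}{20}\big(\tfrac45\big)^{6-n},\qquad d_n=D^{g_n/2},\qquad 0\le n\le6.
\]
Thus $g_6=1.55$, $g_5=1.24$, $0.4<g_0<0.407$, and
$g_0+\frac14\sum_{j<n}g_j=g_n$. For $0\le i\le63$ with binary digits
$i_0,\dots,i_5$, define a position $X_i$ and a weight $h_i$ by
\[
X_i=\sum_{n=0}^5i_n\big(d_ne_1+\sqrt{d_n}\,\eta\big),\qquad
h_i=\frac14\sum_{n=0}^5i_ng_n.
\]
Note that $|(X_i)_1|\lesssim D^{0.62}$ and $|X_i'|\lesssim D^{0.31}$. The idea is
that a block of $2^n$ resonators has gain $D^{g_n}$. Two such blocks at distance
$d_n$ then have gain $D^{2g_n}d_n^{-3/2}=D^{g_{n+1}}$, which is too small to
excite the feedback of size $d_n^{-3}$.

Next we fix the parameters
\[
\epsilon=D^{-g_0/q},\qquad\delta=\min\Big\{\frac1{40},\frac{g_0}q\Big\},\qquad
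\theta=\frac\delta{20},\qquad\ell=\sqrt{\theta\log D}.
\]
The function $m$ is real, odd, homogeneous of degree one, and smooth away from
the origin. Hence there is $c_1\in(0,1)$ such that
\begin{equation}\label{c1}
\frac{m(\kappa,\zeta)}{m(e_1)}\ge\frac\kappa2\qquad
\text{for }\kappa>0,\ \zeta\in\R^2,\ |\zeta|\le2c_1\kappa.
\end{equation}
Choose a spacing $\rho$ such that $D/\rho$ is an integer and
\begin{equation}\label{rho}
\frac{c_1\ell}4\le\frac{2\pi\sqrt D}\rho\le\frac{c_1\ell}2.
\end{equation}
Let $Y=\{y\in\rho\Z^2:|y|_\infty\le D/10\}$. Then $\rho^{-2}\sim D^{-1}\log D$ and
$|Y|\sim D\log D$.

Finally, fix a smooth $1$-periodic function $U_0$ of zero mean that equals one on
$[-\frac14,\frac14]$, and let $U(x_3)=U_0(x_3/D)$. Define
\begin{equation}\label{flow}
u=Ue_1+\sum_{y\in Y}\sum_{i=0}^{63}w_\epsilon(\cdot-X_i-y),\qquad
f=\PP(u\cdot\nabla u-\Delta u).
\end{equation}
Both fields are smooth and have zero mean, and $u$ is a steady solution of
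\eqref{nse}. The balls $B_{i,y}=X_i+y+B$ are disjoint and lie in the layer
$|x_3|\le D/8$, where $U=1$.

\section{Counting the unstable eigenvalues}\label{sec:count}

The goal of this section is the estimate
\begin{equation}\label{count}
N(u)\gtrsim(D\log D)^{3/2}.
\end{equation}
Let $c_*=m(e_1)(\beta\cdot J_0\Sigma)^{63}$, a nonzero real number. Consider
the numbers
\[
k=\frac1D\Big(2\pi l+\frac\pi2\sgn c_*\Big),\quad l\in\Z,\qquad\text{for which}
\qquad\kappa:=k\sqrt D\in[\ell/2,\ell].
\]
There are $\sim(D\log D)^{1/2}$ of them. For each one, let $Q_k$ be the rectangle
of points
\[
\lambda=ik+\frac{\log(|c_*|D^{1/20})+z}D,\qquad
-1-2\theta\log D\le\re z\le1,\quad|\im z|\le1.
\]
These rectangles are disjoint. For $\lambda\in Q_k$ we have
\begin{equation}\label{lam}
\begin{gathered}
\re\lambda\sim\frac{\log D}D,\qquad|\lambda-ik|\lesssim\frac{\log D}D,\\
|\lambda|\lesssim\Big(\frac{\log D}D\Big)^{1/2},\qquad
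|e^{-\lambda D}|\lesssim D^{-1/20+2\theta}.
\end{gathered}
\end{equation}
We will show that each $Q_k$ contains $|Y|$ eigenvalues of $\LL$, which gives
\eqref{count}. We let $\LL$ act on all divergence-free fields. This adds no
unstable modes, because the range of $\LL$ consists of fields of zero mean.

Let $\LL_U$ be the linearization at $Ue_1$. Since $|U'|\lesssim D^{-1}$, the
energy estimate shows that $R_U=(\lambda-\LL_U)^{-1}$ exists on $Q_k$, with norm
at most $D$ in $L^2$. Let $\mathcal G(\lambda)$ be the operator
$F\mapsto-R_U\PP\dv F$, with both $F$ and its image restricted to the union of
the balls. On this union, let $\mathbf A$, $\mathbf O$, and $\mathbf T$ be the
block diagonal operators with blocks $A_{w_\epsilon}$, $\OO_\lambda$, and
$T(\lambda)$.

By Subsection~\ref{sec:compact}, the number of eigenvalues of $\LL$ in $Q_k$ is
the index of
\[
1-\mathcal G\mathbf A=\big(1-(\mathcal G-\mathbf O)\mathbf T\big)(1-\mathbf O\mathbf A).
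\]
By \eqref{lam} and \eqref{T}, the last factor is invertible on $Q_k$, and
\begin{equation}\label{T2}
\|D^{-g_0}T(\lambda)v-(v,\psi)A_w\phi\|_2\lesssim D^{-\delta}\|v\|_2.
\end{equation}
Let $\mathcal K(\lambda)$ be obtained from $(\mathcal G-\mathbf O)\mathbf T$ by
multiplying each block from $B_{j,\tilde y}$ to $B_{i,y}$ by $D^{h_j-h_i}$. This
is a conjugation, so it remains to find the index of $1-\mathcal K$.

We compare $\mathcal K$ with an operator $\MM$ of finite rank. Let
\[
J(y)=\int_\R e^{iks}\,\Gamma(se_1+y,D)\,ds,\qquad
|J(y)|\lesssim(|y|+\sqrt D)^{-3}.
\]
For $v=(v_{i,y})$, with $v_{i,y}\in L^2(B)$, put $s_{i,y}=(v_{i,y},\psi)$. We
define $\MM v$ to be constant on each ball, with values
\begin{equation}\label{M}
\begin{split}
(\MM v)_{j+1,y}&=e^{-\lambda(X_{j+1}-X_j)_1}\,s_{j,y}\,J_0\Sigma,
\qquad0\le j\le62,\\
(\MM v)_{0,y}&=D^{g_6}e^{-\lambda(D+(X_0-X_{63})_1)}
\sum_{\tilde y\in Y}s_{63,\tilde y}\,J(y-\tilde y)\Sigma .
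\end{split}
\end{equation}
The first line passes a signal along an amplifier. The second line carries it
around the box.

\begin{Lemma}\label{le:main}
For $\lambda\in Q_k$ we have $\|\MM\|\lesssim D^{3\theta}$ and
$\|\mathcal K-\MM\|\lesssim D^{-\delta+3\theta}$, uniformly in $k$.
\end{Lemma}

We bound operators by their row and column sums of block norms (Schur's test),
and use that
\begin{equation}\label{sum}
\sum_{y\in\rho\Z^2}(R+|y|)^{-n}\lesssim\rho^{-2}R^{2-n}\qquad
\text{for }R\ge\rho,\ n\ge3.
\end{equation}
In particular, $\sum_y|J(y)|\lesssim D^{-3/2}\log D$. With \eqref{lam}, this
gives the bound on $\MM$.

In view of \eqref{T2}, a block of $\mathcal G-\mathbf O$ from a ball of type $j$
to a ball of type $i$ enters $\mathcal K$ with the factor $D^{\omega_{ij}}$,
where $\omega_{ij}=g_0+h_j-h_i$. Let $n$ be the highest binary digit in which
$i$ and $j$ differ. Then $(X_i-X_j)_1$ has size $\sim d_n$ and the sign of $i-j$,
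and
\begin{equation}\label{omega}
\omega_{ij}=\tfrac34g_n\ \text{ if }i=j+1,\quad
\omega_{ij}\le\tfrac34g_n-\tfrac14g_0\ \text{ if }i>j+1,\quad
\omega_{ij}\le\tfrac54g_n\ \text{ if }i<j.
\end{equation}
Moreover, $\omega_{0,63}=g_6$, and $\omega_{ij}\le g_6-\frac14g_0$ for all other
pairs.

Let $R_1$ be the resolvent for the uniform stream $U\equiv1$. In the next two
subsections we replace $R_U$ by $R_1$, and then we estimate the difference. The
kernel of $-R_1\PP\dv$ is the periodization of $O_\lambda$. So for fixed $i$ and
$j$, a row or a column of blocks is made of the terms
\[
O_\lambda(x+rDe_1+y),\qquad x\in X_i-X_j+2B,\quad r\in\Z,\quad y\in\rho\Z^2,
\]
and each pair $(r,y)$ occurs at most once. Subtracting $\mathbf O$ removes the
term with $i=j$, $r=0$, $y=0$. All bounds below hold with the supremum over $x$
taken in each term.

\subsection{Direct interactions}
Let $r=0$, and first let $y=0$. By \eqref{decay} and \eqref{omega}, the pairs
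$i>j+1$ contribute $D^{\omega_{ij}}d_n^{-3/2}\le D^{-g_0/4}$. The pairs $i<j$
contribute $D^{\omega_{ij}}d_n^{-3}\le D^{-g_0/4}$.

For $i=j+1$ we have $x_1=d_n(1+O(D^{-1/40}))$ and
$x'=\sqrt{d_n}(\eta+O(D^{-1/40}))$, because $g_0/16>1/40$. Substituting
$t=x_1-s$ in \eqref{oseen} gives
\[
O_\lambda(x)=e^{-\lambda x_1}\int_{-\infty}^{x_1}e^{\lambda s}\,
\Gamma(se_1+x',x_1-s)\,ds.
\]
The range $|s|>\sqrt{d_n}D^{1/40}$ contributes $O(d_n^{-3/2}D^{-3/40})$. In the
remaining range, both $|\lambda s|$ and $|s|/d_n$ are $O(D^{-1/40})$. By
\eqref{gamma},
\[
D^{\omega_{ij}}O_\lambda(x)=d_n^{3/2}O_\lambda(x)
=e^{-\lambda(X_i-X_j)_1}J_0+O(D^{-1/40}).
\]
Together with \eqref{T2}, this is the first line of \eqref{M}, up to
$O(D^{-\delta})$.

Now let $y\ne0$, so that $|x'+y|\sim|y|$. Unless $j\ge32>i$, we have
$\omega_{ij}\le g_5$, and the second bound in \eqref{decay} gives the total
\[
D^{g_5}\sum_{y\ne0}|y|^{-3}\lesssim D^{1.24}\rho^{-3}\lesssim D^{-1/4}.
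\]
If $j\ge32>i$, then $x_1\le-d_5/2$. The third bound in \eqref{decay} and
\eqref{sum} give the total
\[
D^{g_6}\rho^{-2}d_5^{-1}\lesssim D^{-0.07}\log D.
\]

\subsection{Interactions around the box}
Let $r\ne0$. The corresponding terms are
\[
\int_0^\infty e^{-\lambda t}\,\Gamma(se_1+x'+y,t)\,dt,\qquad s=x_1+rD-t.
\]

Consider first the range $|s|>D^{3/4}$. Summation over $y$ bounds the integrand
by $e^{-t\re\lambda}\rho^{-2}s^{-2}$. The sum of $s^{-2}1_{|s|>D^{3/4}}$ over all
$r$ is $D$-periodic in $t$, and $D\re\lambda\ge1$. So the total is
$O(\rho^{-2}D^{-3/4})=O(D^{-7/4}\log D)$.

The range $|s|\le D^{3/4}$ occurs only for $r\ge1$. There $t\sim rD$ and
$|e^{-\lambda t}|\lesssim|e^{-\lambda D}|^r$. By \eqref{lam} and \eqref{sum}, the
terms with $r\ge2$ add up to
\[
O\big(|e^{-\lambda D}|^2\rho^{-2}D^{-1/2}\big)=O(D^{-1.6+4\theta}\log D).
\]
For $r=1$ and $|s|\le D^{3/4}$ we have
$|e^{\lambda s}-e^{iks}|\lesssim D^{-1/4}\log D$ and
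\[
|\Gamma(se_1+x'+y,D+x_1-s)-\Gamma(se_1+y,D)|
\lesssim D^{-0.19}(|s|+|y|+\sqrt D)^{-4}.
\]
Hence these terms equal $e^{-\lambda(D+x_1)}J(y)$, with errors whose sum over $y$
is $O(D^{-1.69}\log D)$.

After multiplication by $D^{\omega_{ij}}\le D^{1.55}$, all the errors in this
subsection are $O(D^{-1/40})$. The lateral periodic images have $|y|\ge D/2$, so
the sum of $|J(y)|$ over them is $O(D^{-2}\log D)$, and they may be dropped as
well. The remaining terms $e^{-\lambda(D+x_1)}J(y)$ contribute
$O(D^{-g_0/4+3\theta})$ unless $(i,j)=(0,63)$. For this pair, by \eqref{T2}, they
give the second line of \eqref{M}, up to $O(D^{-\delta+3\theta})$.

\subsection{The effect of the shear}
Let $\mathcal Ev=(U-1)\partial_1v+U'v_3e_1$. Its coefficients are supported in
the region $\Omega=\{D/4\le|x_3|\le D/2\}$, and
\[
R_U-R_1=-R_1\PP\mathcal ER_1+R_1\PP\mathcal ER_U\PP\mathcal ER_1.
\]
Let $F$ and $h$ have unit $L^2$ norm and be supported in one ball each. Put
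$v=R_1\PP\dv F$ and $v^*=R_1^*\PP h$.

By scaling from the unit torus, the $n$th derivatives of the kernel of
$e^{t\Delta}\PP$ are $O(D^{-3-n})$ at distances at least $D/8$, uniformly in
$t>0$. Transport by the stream does not change $x_3$. Integrating against
$e^{-t\re\lambda}$, we obtain on $\Omega$
\[
|\nabla^nv|\lesssim D^{-3-n},\qquad|\nabla^nv^*|\lesssim D^{-2-n},\qquad n=0,1.
\]
Therefore $|(\mathcal Ev,v^*)|\lesssim D^{-3}$ and
\[
|(R_U\PP\mathcal Ev,\mathcal E^*v^*)|\lesssim D\cdot D^{-5/2}\cdot D^{-3/2}=D^{-3}.
\]
So replacing $R_U$ by $R_1$ changes each block of $\mathcal G$ by $O(D^{-3})$. It
changes $\mathcal K$ by $O(D^{g_6-3}|Y|)=O(D^{-0.45}\log D)$. This completes the
proof of Lemma~\ref{le:main}.

\subsection{Finishing the count}
Define the $|Y|\times|Y|$ matrix
\[
H_{y\tilde y}=\frac{D^{3/2}}{i\,m(e_1)}\,\beta\cdot J(y-\tilde y)\Sigma .
\]

\begin{Lemma}\label{le:H}
The matrix $H$ is Hermitian, and $D^{-2\theta}\le H\le1$ for large $D$.
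\end{Lemma}

\begin{proof}
The Fourier transform of $\beta\cdot J\Sigma$ at $\xi'\in\R^2$ is
$i\,m(k,-\xi')e^{-D(k^2+|\xi'|^2)}$. By Poisson summation, $H$ is a finite
section of a convolution on $\rho\Z^2$ whose symbol takes the real values
\[
\frac D{\rho^2}\,e^{-\kappa^2}\sum_\zeta\frac{m(\kappa,-\zeta)}{m(e_1)}\,
e^{-|\zeta|^2}.
\]
Here $\zeta$ runs over a translate of the lattice $2\pi\sqrt D\rho^{-1}\Z^2$.

By \eqref{c1}, the terms with $|\zeta|\le c_1\ell$ are positive. By \eqref{rho},
one of them has $|\zeta|\le c_1\ell/2$, and it is at least
$\frac\kappa2e^{-c_1^2\ell^2/4}$. The terms with $|\zeta|>c_1\ell$ add up to
$O(\ell e^{-c_1^2\ell^2})$. Hence the symbol lies between
$e^{-2\ell^2}=D^{-2\theta}$ and $C\ell^3e^{-\ell^2/4}\le1$.
\end{proof}

The operator $\MM$ acts on the numbers $s_{i,y}$ as a cyclic shift in $i$. By
\eqref{M} and the definition of $Q_k$, one full cycle multiplies the vector
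$(s_{0,y})_{y\in Y}$ by
\[
i\,c_*D^{1/20}e^{-\lambda D}H=e^{-z}H.
\]
So the index of $1-\MM$ is the number of zeros of $\det(1-e^{-z}H)$ in the
rectangle. These zeros are the real logarithms of the eigenvalues of $H$. By
Lemma~\ref{le:H}, all $|Y|$ of them lie inside.

On the horizontal sides of the rectangle, the eigenvalues of $e^{-z}H$ have
argument $\pm1$. On the vertical sides, their moduli are at most $e^{-1}$ or at
least $e$. Since $H$ is Hermitian, $\|(1-e^{-z}H)^{-1}\|\lesssim1$ on
$\partial Q_k$.

To solve $(1-\MM)v=g$, we go once around the cycle. This gives
$(1-e^{-z}H)s_0=O(D^{3\theta}\|g\|)$, where $s_0=(s_{0,y})_{y\in Y}$. The first
line of \eqref{M} then bounds the whole vector $(s_{i,y})$ by
$O(D^{3\theta}\|g\|)$, and $v=g+\MM v$. Thus
$\|(1-\MM)^{-1}\|\lesssim D^{6\theta}$ on $\partial Q_k$. By Lemma~\ref{le:main},
\[
\|(1-\MM)^{-1}(\mathcal K-\MM)\|\lesssim D^{-\delta+9\theta}\to0.
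\]
For large $D$, the index of $1-\mathcal K$ is therefore $|Y|$ in every $Q_k$.
This proves \eqref{count}.

\section{Proof of Theorem \ref{thm}}

\subsection{Estimates in terms of the Grashof number}
We have $\dv(U^2e_1\otimes e_1)=0$, so \eqref{flow} gives
\[
f=\PP\dv\big(u\otimes u-U^2e_1\otimes e_1-\nabla u\big).
\]
The tensor in parentheses is $O(1)$ on the $64|Y|$ balls and $O(D^{-1})$
elsewhere. Hence $\|f\|_{H^{-1}}^2\lesssim D\log D$. On the other hand,
$\|f\|_{H^{-1}}^2\ge\|\nabla u\|_2^2\gtrsim|Y|$. Therefore
\[
G=D^{1/2}\|f\|_{H^{-1}}\sim D(\log D)^{1/2},
\]
and \eqref{count} becomes
\[
N(u)\gtrsim D^{3/2}(\log D)^{3/2}\sim G^{3/2}(\log G)^{3/4}.
\]
The constants depend only on $w$, $\eta$, and $U_0$, which were fixed once and
for all. Letting $D\to\infty$ and rescaling to the given $\nu$ and $L$ proves the
first assertion of the theorem.

\subsection{Estimates in terms of Kolmogorov's number}
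By \eqref{kG}, every Leray--Hopf solution with the force $f$ satisfies
$(L\kd)^3\le G^{3/2}$. Together with \eqref{dim}, this gives
\[
\dim_{\mathrm H}\mathcal A\ge N(u)\gtrsim(\log G)^{3/4}\sup(L\kd)^3,
\]
which completes the proof of Theorem~\ref{thm}. Since $G$ can be arbitrarily
large, both assertions of Conjecture~\ref{conj} fail. \qed

\end{document}
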